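# On the Optimality of Factor-Two Algorithms for Scheduling with Precedence Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract**

Kumar, Manokaran, Tulsiani and Vishnoi showed that, under the Unique Games Conjecture, a natural LP is optimal for Vertex Cover and for every strict monotone CSP. Their reduction does not reach structured special cases. A prominent one is minimizing weighted completion time on one machine with precedence constraints, where the Vertex Cover LP gives the best known ratio, 2. A matching lower bound has been known only under an unproved strengthening of the Unique Games Conjecture.

We prove that the ratio 2 is optimal unless NP has subexponential-time algorithms. Under the same assumption, Graham's ratio 2 for makespan on identical machines is optimal. Makespan on related machines, treewidth, pathwidth and minimum fill-in have no constant-factor approximation.

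The proofs start from the Khot–Saket hardness of bipartite expansion. The new ingredient is a distribution over subcubes. When the input expands, the probability that a random subcube lies inside any given set is an almost increasing function of its base point. A robust form of Harris's inequality then forces any two large families of subcubes to meet.

## 1 Introduction

Covering problems are usually approximated by rounding a linear program, and one would like to know when nothing better is possible. Kumar, Manokaran, Tulsiani and Vishnoi [KMTV09] answered this for strict monotone CSPs, assuming the Unique Games Conjecture (UGC). Recent preprints prove the UGC [OAI26a] and, directly, the factor-two hardness of Vertex Cover [OAI26b]. These results allow any pattern of constraints. Covering problems that arise in applications often have a global structure, which the reductions do not produce. We begin with a classical example.

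**Scheduling on one machine.** In $1|\mathrm{prec}|\sum w_jC_j$, each job $j$ has a processing time $p_j$ and a weight $w_j$, and the jobs are partially ordered by $\preceq$. The goal is a linear extension that minimizes the weighted sum of completion times. Write $i\parallel j$ for incomparable jobs, and let $x_{ij}$ indicate that $i$ runs before $j$.

$$
\begin{aligned}
\text{minimize}\quad & \sum_{i\preceq j}p_iw_j+\sum_{i\parallel j}p_iw_j\,x_{ij}\\
\text{subject to}\quad & x_{il}+x_{kj}\ge 1 && \text{whenever } i\parallel l,\ k\parallel j,\ i\preceq j,\ k\preceq l,\\
& x_{ij}\ge 0 && \text{whenever } i\parallel j.
\end{aligned}
$$

<p align="center">Figure 1: LP for single-machine scheduling</p>

Up to a fixed cost, this is the Vertex Cover LP of an auxiliary graph. Every vertex cover of that graph can be converted into a schedule that costs no more [CS05, AM09]. Rounding at $1/2$ therefore gives a 2-approximation, a ratio first obtained in [HSSW97] and never improved.

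Ambühl, Mastrolilli and Svensson [AMS11] ruled out a PTAS, assuming that NP has no randomized subexponential-time algorithms. Bansal and Khot [BK09] obtained the tight factor $2-\varepsilon$, but they had to add an expansion property to the UGC.

Some global property of this kind is needed. Under the disjoint union of many Unique Games instances, the reduction of [KMTV09] outputs a disjoint union. A disjoint union of many equal scheduling instances is far from the worst case, since its parts can run one after another.

**Scheduling on parallel machines.** Makespan with precedence constraints is in a similar state. On identical machines, Graham's 1966 ratio of 2 [Gra66] is still the best known, and $4/3$ is the NP-hardness threshold that has been reached [LR78]. Svensson [Sve11] proved hardness $2-\varepsilon$ under the Bansal–Khot hypothesis.

On $m$ machines of different speeds, the best known ratio is $O(\log m/\log\log m)$ [CS99, Li17]. Bazzi and Norouzi-Fard [BN15] excluded constant ratios under a further hypothesis about layered graphs. All three scheduling problems appear in the list of open problems of Schuurman and Woeginger [SW99].

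### 1.1 Our Work

We prove these lower bounds under a standard worst-case assumption. Let
$$\mathsf{SUBEXP}=\bigcap_{\alpha>0}\mathsf{DTIME}\big(2^{n^\alpha}\big).$$
Call a problem *hard* if a polynomial-time algorithm for it would imply $\mathsf{NP}\subseteq\mathsf{SUBEXP}$. The assumption $\mathsf{NP}\not\subseteq\mathsf{SUBEXP}$ is much weaker than the Exponential Time Hypothesis. In particular, a $2^{o(n)}$-time algorithm for 3SAT would not by itself contradict it.

**Main Result.**

**Theorem 1.1.** *For all constants $\varepsilon>0$ and $C\ge1$, it is hard to approximate*

1. *$1|\mathrm{prec}|\sum w_jC_j$ within $2-\varepsilon$;*
2. *$P|\mathrm{prec}|C_{\max}$ within $2-\varepsilon$, even with unit-length jobs, and whether or not preemption is allowed;*
3. *$Q|\mathrm{prec}|C_{\max}$ within $C$.*

The first two parts are tight. In particular, no efficient algorithm beats the rounding of the LP in Figure 1.

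The same gadget yields a strong gap for vertex expansion in undirected graphs.

**Theorem 1.2.** *For every $\varepsilon>0$, it is hard to distinguish the following two cases for an $n$-vertex graph $G$.*

1. Completeness: *One can delete at most $\varepsilon n$ vertices so that every remaining component has at most $\varepsilon n$ vertices.*
2. Soundness: *Every two disjoint sets of at least $\varepsilon n$ vertices are joined by an edge.*

**Corollary 1.3.** *It is hard to approximate any of the following within any constant factor: treewidth, pathwidth, treedepth, minimum balanced vertex separator, minimum fill-in and minimum interval completion.*

*For every $\varepsilon>0$, it is also hard to decide whether a bipartite graph with $n$ vertices per side has a balanced biclique of side at least $(1/2-\varepsilon)n$, or has none of side at least $\varepsilon n$.*

We do not prove NP-hardness. Our reductions are deterministic and run in polynomial time. The assumption enters only through a theorem of Khot and Saket [KS16], stated below as Theorem 2.1. An NP-hardness proof for their problem would make every statement above an NP-hardness result.

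### 1.2 Overview and Techniques

Khot and Saket give a bipartite graph with sides $U$ and $V$. In the YES case, some set $S^*\subseteq V$ of density $\beta$ has a neighborhood of density at most $\gamma$. In the NO case, every set of density $\tau\beta$ has a neighborhood covering nearly all of $U$. The constants $\tau$ and $\gamma$ can be as small as we like.

This is a large gap, but its YES case is loose. We have no control over $\beta$, which may be far smaller than $\gamma$, so $S^*$ may itself expand enormously. A factor-two bound for scheduling needs sets that barely expand at all.

We pass to a random subset $X\subseteq V$, sampled so that $|X\cap S^*|$ has a large constant mean. This count is the intended solution. We attach to $X$ a random set $D$ of elements that may be added to it, and consider the *box* of all sets between $X$ and $X\cup D$. The set $D$ has two parts:

- a list of at most $\xi/\beta$ random elements of $V$, where $\xi$ is small;
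- the entire neighborhoods of a few random elements of $U$, which we call *wildcards*.

In the YES case $D$ usually misses $S^*$, so the count is constant on the box.

In the NO case, the two parts defeat different kinds of cheating. A majority-like property of $X$ is changed by adding a suitable part of the list. A property such as "$X$ meets $S$", for a set $S$ of density about $\beta$, survives the list. It is changed by a wildcard, because almost every wildcard has a neighbor in $S$. The number of wildcards we need does not depend on $\beta$, so we can afford them by taking $\gamma$ small.

No structure theorem is needed to combine the two effects. For any family $\mathcal A$ of sets, let $g_{\mathcal A}(X)$ be the probability that the box at $X$ lies inside $\mathcal A$. We show that the negative part of the gradient of $g_{\mathcal A}$ is small in $L^2$. Two such functions cannot have a significantly negative correlation. If $\mathcal A$ and $\mathcal B$ are disjoint, then $g_{\mathcal A}g_{\mathcal B}=0$, so one of the two has small mean.

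### 1.3 Further Discussion and Related Work

**Expansion hypotheses.** The Small-Set Expansion Hypothesis [RS10] is known to rule out constant-factor approximations for treewidth, pathwidth and interval completion [WAPL14]. It also gives the biclique gap of Corollary 1.3 [Man18]. Bonnet [Bon25] proved that approximating treewidth within $1.00005$ is NP-hard. The best known ratio for treewidth $w$ is $O(\sqrt{\log w})$ [FHL08].

To our knowledge, neither this hypothesis nor that of Bansal and Khot is known to follow from the UGC. We prove neither of them. We obtain these consequences from [KS16], which builds on Khot's quasi-random PCP [Kho06].

**Sources of the ideas.** Testing an entire subcube comes from the long code test of [BK09]. Taking many samples from a small-set instance to obtain balanced sets appears in [RST12, Man18]. The two kinds of cheating above are suggested by the theory of sharp thresholds [Fri99]. Lemma 4.2 is a robust version of Harris's inequality [Har60], with the usual martingale proof.

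The passage from layered graphs to scheduling in Section 3 follows [Woe03, BK09, Sve11, BN15], and we include proofs for completeness. Our contribution is the wildcard gadget, its analysis, and the two gap theorems that result.

### 1.4 Rest of the paper

Section 2 states the properties of the gadget and reduces Theorem 1.1 to a gap theorem for layered graphs. Section 3 derives the scheduling bounds from that theorem. Section 4 constructs the gadget and the layered graphs. Section 5 proves Theorem 1.2 and Corollary 1.3. The appendix (Section 6) contains two auxiliary proofs.

## 2 Proof of Theorem 1.1

### 2.1 Preliminaries

An instance of $\mathrm{BE}(\beta,\tau,\gamma)$ is a bipartite graph with sides $U$ and $V$. Write $N(\cdot)$ for neighborhoods in this graph. The task is to distinguish:

- **YES:** some $S^*\subseteq V$ has $|S^*|\ge\beta|V|$ and $|N(S^*)|\le\gamma|U|$.
- **NO:** every $S\subseteq V$ with $|S|\ge\tau\beta|V|$ has $|N(S)|\ge(1-\gamma)|U|$.

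**Theorem 2.1** (Khot and Saket [KS16]). *Fix $\tau,\gamma>0$. If $\mathrm{BE}(\beta,\tau,\gamma)$ can be solved in polynomial time for every constant $\beta>0$, then $\mathsf{NP}\subseteq\mathsf{SUBEXP}$.*

To prove that a problem is hard, it therefore suffices to fix $\tau,\gamma$ and give a reduction that is polynomial for each constant $\beta$.

Replacing every vertex of $V$ by the same number of twins preserves both cases, so we may assume that $\beta|V|$ exceeds any given constant. In the YES case we shrink $S^*$ to exactly $\lceil\beta|V|\rceil$ elements.

For a real number $z$, put $z_+=\max(z,0)$ and $z_-=\max(-z,0)$. We assume throughout that $1/\varepsilon$ and $1/\xi$ are integers, each at least $10$.

### 2.2 The Box Gadget

For $X,D\subseteq V$, define
$$\mathrm{Box}(X,D)=\{Y: X\subseteq Y\subseteq X\cup D\}.$$

**Lemma 2.2.** *For every $\xi$ there are $\tau,\gamma>0$ with the following property. For every constant $\beta$ and every instance of $\mathrm{BE}(\beta,\tau,\gamma)$, there are independent random sets $X,D\subseteq V$ satisfying:*

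1. Size: *$\mathbf E|X|$ is bounded by a constant, and the probability of any given value of $X$ is computable in polynomial time. The values of $D$ and their probabilities can be listed in polynomial time.*
2. Completeness: *In the YES case, $\mathbf P[D\cap S^*\ne\emptyset]\le3\xi$, and $\mathbf P[\,|X\cap S^*|=a\,]\le\xi$ for every $a$.*
3. Soundness: *In the NO case, any two disjoint families $\mathcal A,\mathcal B$ of subsets of $V$ satisfy*
$$\mathbf P[\mathrm{Box}(X,D)\subseteq\mathcal A]\cdot\mathbf P[\mathrm{Box}(X,D)\subseteq\mathcal B]\le\xi .$$

The lemma is proved in Section 4.2. We apply it to construct layered graphs. A *$k$-layered graph* has layers $V_1,\dots,V_k$, each of size $n$, and each arc goes from some $V_i$ to $V_{i+1}$.

**Theorem 2.3.** *For every $k\ge2$ and every $\varepsilon$, it is hard to distinguish the following two cases for a $k$-layered graph in which $\varepsilon n$ is an integer and $n\ge k$.*

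1. Completeness: *The vertices of each layer can be ranked $1,\dots,n$ so that every arc $x\to y$ has $\mathrm{rank}(x)\le\mathrm{rank}(y)+\varepsilon n$.*
2. Soundness: *For every $i<k$, and all $A\subseteq V_i$ and $B\subseteq V_{i+1}$ of size at least $\varepsilon n$, there is an arc from $A$ to $B$.*

Theorem 2.3 is proved in Section 4.3. The next section deduces Theorem 1.1 from it.

## 3 The Scheduling Algorithms and their Optimality

In each reduction, a vertex of the layered graph becomes a set of jobs. For every arc $x\to y$, all jobs of $x$ precede all jobs of $y$. A vertex *starts* when its first job starts and *finishes* when its last job finishes. Put $e=\varepsilon n$.

Given a feasible schedule, let $T_0=0$. Let $T_i$ be the earliest time by which more than $(1-\varepsilon)n$ vertices of $V_i$ have finished.

**Fact 3.1.** *In the soundness case, for $1\le i\le k$, more than $(1-2\varepsilon)n$ vertices of $V_i$ are processed entirely within $[T_{i-1},T_i]$.*

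*Proof.* The case $i=1$ is immediate. For $i>1$, at least $\varepsilon n$ vertices of $V_{i-1}$ do not finish before $T_{i-1}$. None of them has an arc to a vertex that starts before $T_{i-1}$. Hence fewer than $\varepsilon n$ vertices of $V_i$ start before $T_{i-1}$, while more than $(1-\varepsilon)n$ finish by $T_i$. □

**One machine.** Use two layers. A vertex of $V_1$ is one job with $p=1$ and $w=0$. A vertex of $V_2$ is one job with $p=0$ and $w=1$.

In the completeness case, run $V_1$ in order of rank, and run each job of $V_2$ as soon as it is available. The job of rank $r$ in $V_2$ finishes by time $r+e$. The cost is at most $n(n+1)/2+\varepsilon n^2$.

In the soundness case, $T_1\ge(1-\varepsilon)n$. By Fact 3.1, at least $(1-2\varepsilon)n$ jobs of $V_2$ finish no earlier than $T_1$. The cost is at least $(1-3\varepsilon)n^2$.

The ratio tends to $2$ as $\varepsilon\to0$; note that $n\ge1/\varepsilon$. This proves Theorem 1.1(1).

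**Identical machines.** Use $2k$ layers, put $h=n/\varepsilon$, and provide $h+n$ machines. A vertex in an odd layer is a *block* of $h$ independent unit jobs. A vertex in an even layer is a *chain* of $n$ unit jobs.

In the completeness case, let $t_a=a(n+2e+1)$ for $0\le a<k$, and schedule as follows.

- Run the block of rank $r$ in layer $2a+1$ on the first $h$ machines during $[t_a+r-1,\ t_a+r]$.
- Run the chain of rank $r$ in layer $2a+2$ on machine $h+r$ during $[t_a+r+e,\ t_a+r+e+n]$.

No machine is used twice at once. The predecessors of the chain have rank at most $r+e$, so they finish by $t_a+r+e$. The predecessors of the block of rank $r$ in layer $2a+3$ finish by $t_a+r+2e+n=t_{a+1}+r-1$. So the schedule is feasible, and its makespan is at most $(k+1)(n+2e+1)$.

In the soundness case, apply Fact 3.1 to each layer. An even layer has $T_i-T_{i-1}\ge n$, since a whole chain runs in this interval. An odd layer has
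$$T_i-T_{i-1}\ge\frac{(1-2\varepsilon)nh}{h+n}\ge(1-3\varepsilon)n .$$
Both bounds hold with preemption. The makespan is therefore at least $2k(1-3\varepsilon)n$. Taking $k$ large and $\varepsilon$ small proves Theorem 1.1(2).

**Related machines.** Use $k\ge10$ layers, with $\varepsilon=1/k$ and $b=kn$. A vertex of $V_i$ consists of $b^{2(k-i)}$ independent jobs of size $b^{i-1}$. For each $i$, there is a group of $b^{2(k-i)}$ machines of speed $b^{i-1}$. The instance has polynomial size, and group $i$ processes one vertex of $V_i$ in one unit of time.

In the completeness case, run the vertex of rank $r$ in $V_i$ on group $i$, in the unit slot ending at $(i-1)(e+1)+r$. Its predecessors finish by $(i-2)(e+1)+r+e$, which is the start of that slot. The makespan is at most $n+k(e+1)\le3n$.

In the soundness case, consider a schedule of makespan less than $b$. No job of $V_i$ runs on a group $j<i$, because it would take time at least $b$ there. The groups $j\ge i$ have total speed
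$$\sum_{j\ge i}b^{2k-j-1}\le 2b^{2k-i-1},$$
and one vertex of $V_i$ has total size $b^{2k-i-1}$. Fact 3.1 gives $T_i-T_{i-1}\ge(1-2\varepsilon)n/2$ for every $i$.

Thus every schedule has makespan at least $(k-2)n/2$. The gap is at least $(k-2)/6$, which proves Theorem 1.1(3). □

## 4 The Box Gadget

### 4.1 The Distribution

**Parameters.** Given $\xi$, set
$$\Lambda=\frac2{\xi^2},\qquad W=\frac{4\Lambda}{\xi^3},\qquad \tau=\frac{\xi^2}{2\Lambda},\qquad\gamma=\frac\xi W .$$
These do not depend on $\beta$, and $\gamma\le1/2$. Given also $\beta$ and the instance, set
$$R=\Big\lceil\frac\xi\beta\Big\rceil,\qquad p=\frac{\Lambda}{\lceil\beta|V|\rceil}.$$
By Section 2.1 we may assume that $p\le1/2$. Observe that $p|V|\le\Lambda/\beta$.

**The random sets.**

1. Put each element of $V$ into $X$ independently with probability $p$.
2. Choose $r\in\{0,\dots,R-1\}$ and $w\in\{0,\dots,W-1\}$ uniformly.
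3. Choose $v_1,\dots,v_r\in V$ and $u_1,\dots,u_w\in U$ uniformly, and let
$$D=D_{r,w}=\{v_1,\dots,v_r\}\cup N(u_1)\cup\dots\cup N(u_w).$$

All choices are independent. The lengths $r$ and $w$ are random so that one further element, or one further wildcard, has little effect on average.

### 4.2 Properties of the Gadget

The size property in Lemma 2.2 holds because $\Lambda/\beta$, $R$ and $W$ are constants.

**Proof of completeness in Lemma 2.2.** The set $S^*$ has density at most $2\beta$, and $r\le\xi/\beta$. So some $v_i$ lies in $S^*$ with probability at most $2\xi$. Some $u_i$ lies in $N(S^*)$ with probability at most $W\gamma=\xi$.

The count $|X\cap S^*|$ is binomial, with variance $\Lambda(1-p)\ge1/\xi^2$. A binomial variable with variance $\sigma^2$ takes each value with probability at most $1/\sigma$, which here is at most $\xi$. □

For soundness, we measure how far a function $f:2^V\to[0,1]$ is from being increasing by
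$$\mathrm{loss}(f)=p\sum_{v\in V}\mathbf E_X\Big[\big(f(X)-f(X\cup\{v\})\big)_+^2\Big].$$
For a family $\mathcal A\subseteq 2^V$, define
$$g_{\mathcal A}(X)=\mathbf P_D[\mathrm{Box}(X,D)\subseteq\mathcal A].$$

**Lemma 4.1.** *In the NO case, $\mathrm{loss}(g_{\mathcal A})\le\xi^2$ for every family $\mathcal A$.*

*Proof.* Fix any set $X$; the bound will hold for each $X$ separately. Call $D$ *safe* if $\mathrm{Box}(X,D)\subseteq\mathcal A$. Every subset of a safe set is safe. Define
$$K(D)=\{v\in V: D\text{ is safe and }D\cup\{v\}\text{ is not}\},\qquad \kappa(D)=\frac{|K(D)|}{|V|}.$$
We have
$$\mathrm{Box}(X,D\cup\{v\})=\mathrm{Box}(X,D)\cup\mathrm{Box}(X\cup\{v\},D).$$
So if $D$ is safe and $\mathrm{Box}(X\cup\{v\},D)\not\subseteq\mathcal A$, then $v\in K(D)$. Consequently
$$\big(g_{\mathcal A}(X)-g_{\mathcal A}(X\cup\{v\})\big)_+\le\mathbf P_D[v\in K(D)].\tag{1}$$

Let $a_{r,w}$ be the probability that $D_{r,w}$ is safe, for $0\le r\le R$ and $0\le w\le W$. We bound $\kappa$ in two ways.

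*The list.* Appending one uniform element turns $D_{r,w}$ from safe to unsafe exactly when that element lies in $K(D_{r,w})$. Hence $\mathbf E\,\kappa(D_{r,w})=a_{r,w}-a_{r+1,w}$. Averaging over $r$ and $w$, the sum telescopes in $r$ and gives
$$\mathbf E\,\kappa(D)\le\frac1R.\tag{2}$$

*The wildcards.* Suppose that $\kappa(D_{r,w})\ge\tau\beta$. Then $D_{r,w}$ is safe. Since we are in the NO case, a uniform $u\in U$ has a neighbor in $K(D_{r,w})$ with probability at least $1-\gamma\ge1/2$. For such a $u$, the set $D_{r,w}\cup N(u)$ is unsafe. Hence
$$\tfrac12\,\mathbf P[\kappa(D_{r,w})\ge\tau\beta]\le a_{r,w}-a_{r,w+1}.$$
Averaging again, and telescoping in $w$, gives
$$\mathbf P[\kappa(D)\ge\tau\beta]\le\frac2W.\tag{3}$$

Now let $D'$ be an independent copy of $D$. The density of $K(D)\cap K(D')$ is at most $\tau\beta$ if $\kappa(D')<\tau\beta$, and it is always at most $\kappa(D)$. By independence, (2) and (3),
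$$
\frac1{|V|}\sum_{v}\mathbf P[v\in K(D)]^2
=\mathbf E\,\frac{|K(D)\cap K(D')|}{|V|}
\le\tau\beta+\mathbf E\,\kappa(D)\cdot\mathbf P[\kappa(D')\ge\tau\beta]
\le\tau\beta+\frac2{RW}.
$$
Multiply by $p|V|\le\Lambda/\beta$, and use (1) together with $R\ge\xi/\beta$. This gives
$$p\sum_v\big(g_{\mathcal A}(X)-g_{\mathcal A}(X\cup\{v\})\big)_+^2\le\tau\Lambda+\frac{2\Lambda}{\xi W}=\xi^2 .$$
Taking the expectation over $X$ finishes the proof. □

The following correlation inequality is proved in the appendix (Section 6.1).

**Lemma 4.2.** *If $f,g:2^V\to[0,1]$ both have loss at most $\xi^2$, then*
$$\mathbf E[f(X)g(X)]\ge\mathbf E f(X)\,\mathbf E g(X)-\xi .$$

**Proof of soundness in Lemma 2.2.** Every box at $X$ contains $X$. So $g_{\mathcal A}(X)>0$ implies $X\in\mathcal A$, and likewise for $\mathcal B$. As the families are disjoint, $g_{\mathcal A}g_{\mathcal B}=0$ everywhere. Lemmas 4.1 and 4.2 now give $\mathbf E g_{\mathcal A}\cdot\mathbf E g_{\mathcal B}\le\xi$. □

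We record a one-sided consequence.

**Corollary 4.3.** *In the NO case, every upward-closed family $\mathcal F$ satisfies*
$$\mathbf P[X\in\mathcal F]\cdot\mathbf P[\mathrm{Box}(X,D)\cap\mathcal F=\emptyset]\le\xi .$$

*Proof.* The box lies inside $\mathcal F$ exactly when $X\in\mathcal F$. Apply Lemma 2.2 to $\mathcal F$ and its complement. □

### 4.3 The Layered Graph

We now prove Theorem 2.3.

**Parameters.** Let $\delta=\varepsilon/2$ and $t=\lceil(2/\delta)\ln(4/\delta)\rceil$. Define $m_1=0$ and $m_{i+1}=t\,m_i+1$. Choose $\xi$ so that
$$\xi\le\delta^2/8\qquad\text{and}\qquad(3m_k+1)\xi\le\delta .$$
Take $\tau$ and $\gamma$ from Lemma 2.2.

**The Output Instance.** We first describe a graph with a probability distribution $\mu_i$ on each layer $i$.

1. **Vertices.** A vertex of layer $i$ is a tuple $x=(X;D_1,\dots,D_{m_i})$. Under $\mu_i$ its entries are independent and distributed as in Section 4.1. Write $X(x)=X$ and $D(x)=D_1\cup\dots\cup D_{m_i}$.
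2. **Arcs.** For $x$ in layer $i$ and $y$ in layer $i+1$, there is an arc $x\to y$ if
$$X(x)\subseteq X(y)\cup D(y)\qquad\text{and}\qquad D(x)\subseteq D(y).$$

To make the graph small and unweighted, we use the following fact, proved in Section 6.2.

**Fact 4.4.** *Consider constantly many distributions, each on tuples consisting of $X$ and constantly many independent copies of $D$. For any constant $\zeta>0$, one can construct in polynomial time a multiset of $n$ tuples for each distribution, whose uniform distribution is within total variation distance $\zeta$ of it. The size $n$ is common to all of them, and can be taken to be a multiple of any given constant.*

Let $V_i$ be the multiset for $\mu_i$, with $\zeta=\varepsilon/4$ and $n$ a multiple of $k/\varepsilon$. Copies of a tuple are separate vertices, and they inherit its arcs.

**Completeness.** Define
$$\phi(x)=\begin{cases}|X(x)\cap S^*|&\text{if }D(x)\cap S^*=\emptyset,\\ \infty&\text{otherwise.}\end{cases}$$
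Every arc $x\to y$ has $\phi(x)\le\phi(y)$. Indeed, if $\phi(y)<\infty$, then $D(y)$ misses $S^*$. In that case $D(x)$ misses $S^*$ too, and $X(x)\cap S^*\subseteq X(y)\cap S^*$.

By Lemma 2.2, $\phi=\infty$ has probability at most $3m_k\xi$ in each layer. For finite $a$, we get
$$\mu_i[\phi\le a]\le\mathbf P[\,|X\cap S^*|<a\,]+\xi\le\mu_{i+1}[\phi<a]+(3m_k+1)\xi .$$
Thus $\mu_i[\phi\le a]\le\mu_{i+1}[\phi<a]+\delta$. This also holds for $a=\infty$.

Rank each layer in nondecreasing order of $\phi$. For an arc $x\to y$ with $a=\phi(x)$,
$$\mathrm{rank}(x)\le n\big(\mu_i[\phi\le a]+\zeta\big),\qquad\mathrm{rank}(y)\ge n\big(\mu_{i+1}[\phi<a]-\zeta\big).$$
Hence $\mathrm{rank}(x)-\mathrm{rank}(y)\le(\delta+2\zeta)n=\varepsilon n$.

**Soundness.** Let $A$ be a set of tuples of layer $i$ with $\mu_i(A)\ge\delta$. We show that the tuples receiving no arc from $A$ have $\mu_{i+1}$-measure at most $\delta/2$.

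Call a sequence $\mathbf D=(D_1,\dots,D_{m_i})$ *good* if $\mathbf P_X[(X;\mathbf D)\in A]\ge\delta/2$. A random sequence is good with probability at least $\delta/2$.

Write a random tuple of layer $i+1$ as
$$y=(Y;\mathbf D_1,\dots,\mathbf D_t,D),$$
where each $\mathbf D_j$ has length $m_i$. Some $\mathbf D_j$ is good, except with probability $(1-\delta/2)^t\le\delta/4$.

Condition on $\mathbf D_1,\dots,\mathbf D_t$, and fix a good $\mathbf D_j$. Let $\mathcal F$ be the upward closure of $\{X:(X;\mathbf D_j)\in A\}$. It has probability at least $\delta/2$. The pair $(Y,D)$ is independent of the conditioning. By Corollary 4.3, $\mathrm{Box}(Y,D)$ meets $\mathcal F$ except with probability $2\xi/\delta\le\delta/4$.

When the box meets $\mathcal F$, some $x=(X;\mathbf D_j)\in A$ has $X\subseteq Y\cup D$. Also $D(x)\subseteq D(y)$, because $\mathbf D_j$ is part of $y$. So $x\to y$ is an arc, which proves the claim.

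Finally, any set of at least $\varepsilon n$ vertices of a layer consists of copies of tuples of total measure at least $\varepsilon-\zeta\ge\delta$. Hence any two such sets in consecutive layers are joined by an arc. Together with Theorem 2.1, this proves Theorem 2.3. □

## 5 Extension to Undirected Graphs

**Proof of Theorem 1.2.** Choose $\xi\le\varepsilon^2/8$, and take $\tau$ and $\gamma$ from Lemma 2.2. Apply Fact 4.4 to the pair $(X,D)$ with $\zeta=\varepsilon/4$. The resulting $n$ copies are the vertices of $G$.

Two distinct vertices $(X,D)$ and $(X',D')$ are adjacent if their boxes intersect. This happens exactly when $X\setminus X'\subseteq D'$ and $X'\setminus X\subseteq D$, so $G$ can be built in polynomial time.

*Completeness.* Delete the vertices with $D\cap S^*\neq\emptyset$. There are at most $(3\xi+\zeta)n\le\varepsilon n$ of them. On each remaining box the count $|Y\cap S^*|$ is constant, so adjacent remaining vertices have the same count. Each component therefore has at most $(\xi+\zeta)n\le\varepsilon n$ vertices.

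*Soundness.* Suppose that $A$ and $B$ are disjoint sets of at least $\varepsilon n$ vertices with no edge between them. Let $\mathcal A$ be the union of the boxes of the vertices in $A$, and define $\mathcal B$ likewise. These families are disjoint. A random box lies inside each of them with probability at least $\varepsilon-\zeta=3\varepsilon/4$. Since $9\varepsilon^2/16>\xi$, this contradicts Lemma 2.2. □

**Proof of Corollary 1.3.** Let $G$ be the graph of Theorem 1.2, with $\varepsilon$ small. We use one observation about the soundness case:

> If $|Z|\le(1-3\varepsilon)n$, then $G-Z$ has a component with at least $\varepsilon n$ vertices, and fewer than $\varepsilon n$ vertices of $G-Z$ lie outside that component.

Indeed, if all components were smaller than $\varepsilon n$, they could be grouped into two nonadjacent sets of at least $\varepsilon n$ vertices each. The second statement is immediate from soundness.

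*Width parameters.* In the completeness case, the treedepth is at most $2\varepsilon n$. Hence so are the pathwidth and the treewidth.

In the soundness case, any two connected sets of at least $\varepsilon n$ vertices intersect or are adjacent, so these sets form a bramble. By the observation, no set of at most $(1-3\varepsilon)n$ vertices meets all of them. The treewidth is at least the order of any bramble minus one [ST93]. It is therefore at least $(1-3\varepsilon)n-1$, and so are the other two parameters.

*Separators.* A balanced separator is a set whose removal leaves components of size at most $2n/3$. In the completeness case there is one of size at most $\varepsilon n$. In the soundness case, the observation shows that every such set has at least $(1/3-\varepsilon)n$ vertices.

*Fill-in and interval completion.* In the completeness case, make each deleted vertex adjacent to all other vertices, and make each component a clique. The result is an interval graph, hence chordal, with at most $2\varepsilon n^2$ edges.

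We may therefore assume that $G$ has at most $2\varepsilon n^2$ edges, since otherwise the answer is known. In the soundness case, the treewidth bound shows that every chordal supergraph has a clique of size at least $(1-3\varepsilon)n$. At least $n^2/4$ edges must then be added.

*Bicliques.* Take two copies of $V(G)$. Join $x$ on the left to $y$ on the right if they are distinct and nonadjacent in $G$. A biclique is then a pair of disjoint sets with no edge of $G$ between them.

In the completeness case, distributing the components greedily between two sides gives at least $(1/2-\varepsilon)n$ vertices on each. In the soundness case, one side has fewer than $\varepsilon n$ vertices. □

## 6 Appendix

### 6.1 Details of Section 4.2

**Proof of Lemma 4.2.** Order $V$ arbitrarily, and reveal the elements of $X$ in that order. Let
$$\partial_vf(X)=f(X\cup\{v\})-f(X\setminus\{v\}).$$
Let $a_v$ be the expectation of $\partial_vf$ conditioned on the elements before $v$. Define $b_v$ from $g$ in the same way.

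The increment at $v$ of the Doob martingale of $f$ is $(\mathbf 1[v\in X]-p)\,a_v$. Martingale increments are orthogonal, so
$$\mathbf{Cov}(f,g)=p(1-p)\sum_v\mathbf E[a_vb_v],\qquad p(1-p)\sum_v\mathbf E[a_v^2]=\mathbf{Var}f\le\frac14 .$$

The function $\partial_vf$ does not depend on whether $v\in X$. Moreover, $f(X)-f(X\cup\{v\})$ equals $-\partial_vf(X)$ when $v\notin X$, and equals $0$ otherwise. Jensen's inequality gives
$$p(1-p)\sum_v\mathbf E\big[(a_v)_-^2\big]\le p(1-p)\sum_v\mathbf E\big[(\partial_vf)_-^2\big]=\mathrm{loss}(f)\le\xi^2 .$$
The same two bounds hold for $g$ and $b_v$.

Finally, $a_vb_v\ge-(a_v)_-|b_v|-|a_v|(b_v)_-$. By Cauchy–Schwarz,
$$\mathbf{Cov}(f,g)\ge-\xi\cdot\tfrac12-\tfrac12\cdot\xi=-\xi. \qquad\square$$

### 6.2 Details of Section 4.3

**Proof of Fact 4.4.** We have $\mathbf E|X|\le\Lambda/\beta$. By Markov's inequality, the tuples with $|X|>2\Lambda/(\beta\zeta)$ have total probability at most $\zeta/2$. Discard them.

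For each distribution $\mu$, the remaining tuples and their probabilities can be listed in polynomial time. Let $M$ bound their number for all the distributions. Choose $n\ge2M/\zeta$ of polynomial size and with the required divisibility.

Take $\lfloor n\mu(z)\rfloor$ copies of each remaining tuple $z$. This leaves at most $\zeta n/2+M\le\zeta n$ places, which we fill with copies of an arbitrary remaining tuple. The uniform distribution on the result is within total variation distance $\zeta$ of $\mu$. □
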